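\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\Is}{\mathsf{I}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\K}{{\cal K}}
\newcommand{\F}{{\cal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Free energy of quantum spin systems on sparse random graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The interpolation of Guerra and Toninelli shows that the free energy of a
classical spin system on a sparse random graph has a limit when the interaction
satisfies a convexity condition. In this paper we prove that the free energy and
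the ground state energy per spin converge for quantum spin systems on sparse random
graphs and hypergraphs, with arbitrary interactions and at all temperatures.
The proof interpolates under a constraint, as does Panchenko's work
on the generalized Sherrington-Kirkpatrick model.
\end{abstract}

\section{Introduction and main results.}

In \cite{GT} Guerra and Toninelli proved that the free energy of the
Sherrington-Kirkpatrick model converges, by interpolating between a large
system and independent smaller ones. Their method was carried over to classical
spins on sparse random graphs in \cite{FL,BGT,Gam,Sal}, under convexity
conditions that give a sign to the derivative along the interpolation.
Gamarnik \cite{Gam} conjectured that no such condition is needed. In the present paper
we consider the same question for quantum spins.

For quantum systems on sparse random graphs, the existence of the limit is
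presupposed by the quantum cavity method \cite{LSS} and in the study of random quantum
satisfiability \cite{LMSS}. Crawford \cite{Cr} proved it for dense models in a transverse field,
which a path integral turns into classical models. A general interaction has no such
representation with positive weights. Moreover, adding an edge no longer multiplies the
partition function by the Gibbs average of a function of its endpoints, and this identity is
the starting point of \cite{FL,BGT,Gam,Sal}. We know of no earlier result that covers, for example, the
Heisenberg antiferromagnet on a random cubic graph at low temperature.

We now define the model. Fix integers $p,q\geq 2$, a finite set ${\cal T}$ of
{\it marks}, and $c,\beta>0$. An {\it edge} on $V=\{1,\ldots,N\}$ is an element of $V^p\times{\cal T}$,
and a {\it graph} is a finite list of edges. Two vertices are adjacent if they are endpoints of
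the same edge. Let $G_N$ consist of $m=\lfloor cN\rfloor$ independent uniform edges.
Each vertex carries a spin with Hilbert space $\mathbb{C}^q$.

Fix also integers $\Delta,\varrho\geq1$. Let $G^\circ$ be obtained from $G$ by deleting all
edges that contain a vertex of degree greater than $\Delta$. A {\it local rule} assigns to the rooted ball of
radius $\varrho$ around $v$ in $G^\circ$ a Hermitian operator $h_v$ on the spins of this ball,
in a way that is compatible with isomorphisms of marked graphs. We define
\begin{equation}
H_G=\sum_{v\in V}h_v,\qquad Z(G)=\tr e^{-\beta H_G},\qquad F_N=\frac1N\e\log Z(G_N).
\end{equation}
The main step is the following comparison.

\begin{theorem}\label{Th1}
Let $n\to\infty$ and let $N=N(n)$ be any even multiple of $n$. Then, for every local rule,
$\limsup\,(F_N-F_n)\leq 0.$
\end{theorem}

Since $N/n$ is arbitrary, this implies convergence.

\begin{theorem}\label{Th2}
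For every local rule and all $c,\beta>0$, the limit $\lim_{N\to\infty}F_N$ exists.
\end{theorem}

The usual models can be approximated by local rules.

\begin{theorem}\label{Th3}
Let $(h_e)$ be i.i.d. Hermitian operators on $(\mathbb{C}^q)^{\otimes p}$ with $\e\|h_e\|<\infty$, and
let $h_0$ be a Hermitian operator on $\mathbb{C}^q$. Let $H$ be the sum of $h_0$ over all vertices and of $h_e$ over all
edges with distinct endpoints, either of $G_N$ or, for $p=2$, of a uniformly random $d$-regular graph with randomly
oriented edges ($dN$ even). Then $N^{-1}\log\tr e^{-\beta H}$ and
$N^{-1}\lambda_{\min}(H)$ converge in $L^1$ to constants.
\end{theorem}

This includes Heisenberg and $XY$ magnets and spin glasses, quantum Max-Cut,
and the ground state energy of random quantum $p$-SAT. Classical spins correspond to
diagonal operators. We do not obtain a formula for the limit or a rate of convergence.

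Our use of a constraint resembles an idea of Panchenko \cite{Pan}. For spins of variable length, the derivative
in Guerra's interpolation contains a term of the wrong sign that depends only on the
self-overlap, and he makes this term vanish by constraining the self-overlap.
We will constrain a much richer observable. Each vertex receives a {\it label}, which describes
the conditional state of the spins around it. We then move the edges of $G_N$ into blocks of size $n$,
a few at a time, by a quantum Metropolis rule that must preserve the labels at
the endpoints of each edge. The Metropolis rule keeps the free energy from decreasing.
The constraint keeps the graph close to a uniformly random one, up to a term without a sign which
compares the distribution of the labels in a block with their distribution in $V$. We show that this term vanishes.

For dense Gaussian models without convexity, the existence of the limit was recently proved by
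Ho \cite{Ho}, and the limit was identified by Chen, Ho and Issa \cite{CHI}. Both papers constrain the empirical
distribution of the spins, and \cite{Ho} also compares a system with its blocks using
the symmetry between blocks. These arguments need classical spins and Gaussian disorder.
We borrow several other tools. The Metropolis move uses the operator Fourier transform of \cite{CKBG}.
Decorrelation by revealing a few random sites comes from \cite{Mon,RT} and, for quantum states, from \cite{BH}.
The labels are refined by an energy increment argument as in \cite{FK}. The use of polynomials to prove
concentration in quantum states follows \cite{KAAV,EH}, with a polynomial of the kind constructed in \cite{BCWZ}.

\medskip
{\bf Organization of the paper.} Section \ref{SecEnt} introduces the two functionals that we
follow along the interpolation. Section \ref{SecMet} constructs the Metropolis move and
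Section \ref{SecInt} defines the interpolation. In Section \ref{SecHom} we prove that all blocks
have the same distribution of labels. Section \ref{SecRed} reduces Theorems \ref{Th1} and \ref{Th2} to
an a priori estimate for one step, which is proved in Appendix \ref{AppA}. Theorem \ref{Th3} is proved
in Appendix \ref{AppB}.

\section{Entropy functionals.}\label{SecEnt}

We write $C_0$ for constants that depend only on the model. Let $J$ bound both
$\|H_{G+e}-H_G\|$ and the sum of the norms of the terms that act on any one spin.
The {\it $r$-view} of a vertex $v$ is its ball of radius $r$ in $G^\circ$ together
with the number $\min(\deg_G v,\Delta+1)$.

We denote by $\Hs$, $\Is$ and $\Ss$ the Shannon entropy, the mutual information and the von Neumann entropy.
Given a reference law for a random variable $A$, let $\D(A|B)$ be the expected relative entropy,
with respect to this law, of the conditional law of $A$ given $B$. For lists we use product reference laws, so that
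\begin{equation}\label{chain}
\begin{gathered}
\D(A,A'|B)=\D(A|B)+\D(A'|A,B),\\
\D(A|B)\leq \D(A|B,Z)\leq \D(A|B)+\Hs(Z|B).
\end{gathered}
\end{equation}

Divide $V$ into $b=N/n$ blocks of size $n$. Let $\nu_0$ be the uniform law on all edges and
$\nu_1$ the uniform law on the edges whose endpoints lie in one block. Suppose that $A$ is a list of $l\leq m$ edges with
reference law $\nu_0$, and that $B$ determines $l$ and a partition of all edges into a bounded number of classes.
If $\hat\rho$ is the empirical law of the classes in $A$ and $\hat\pi$ is their law under $\nu_0$,
then the method of types gives
\begin{equation}\label{types}
\D(A|B)\geq \e\, l\,\KL(\hat\rho\|\hat\pi)-O(\log N).
\end{equation}

Along the interpolation the graph $G$ is stored in $m$ {\it slots}. Each slot has
{\it kind} $0$ or $1$, and the reference law of its edge is $\nu_0$ or $\nu_1$ accordingly.
The kinds are i.i.d. and equal to $1$ with some probability $u$. If $\rho$ denotes the conditional state of the spins given $G$ and
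the kinds, we define
\begin{equation}
\Phi=\D(G|\mbox{kinds})+\e\bigl(\beta\,\tr\rho H_G-\Ss(\rho)\bigr).
\end{equation}
By the Gibbs variational principle,
\begin{equation}\label{Gibbs}
\Phi\geq-\e\log Z(G).
\end{equation}
We start from $u=0$, $G=G_N$ and the Gibbs state $\rho_G=e^{-\beta H_G}/Z(G)$, so that initially $\Phi=-NF_N$.
We will sometimes {\it retain} further classical variables in the definition of $\Phi$, either by conditioning on them or
by appending them to $G$ with their own reference law. Forgetting such a variable does not increase $\Phi$,
and conditioning on $Z$ increases $\Phi$ by at most $\Hs(Z)$.

The second functional measures the distance of a thinned graph from its reference law.
Reveal each slot independently with probability $s$, and let $\K(s)$ be the relative entropy $\D$ of the
revealed edges, given all the kinds and the set of revealed slots. It is nondecreasing in $s$ and is
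initially zero.

\begin{lemma}\label{Lchange}
Suppose that two joint states of the graph and the spins can be extended by a random set of slots $S$ and a random set
of vertices $\Omega$, so that they have the same marginal on $(S,\Omega)$, the slots outside $S$ and the spins outside $\Omega$.
Suppose that in the second state the edges in $S$ are independent samples from their reference laws. Then
$$\Phi_2\leq\Phi_1+\Hs(S,\Omega)+C_0\,\e(|S|+|\Omega|).$$
\end{lemma}
{\bf Proof.} Condition on $(S,\Omega)$ and then forget the edges in $S$. The latter does not increase the entropic
part of $\Phi_1$ and does not change that of $\Phi_2$. The remaining entropies differ by at most $2|\Omega|\log q$
and the energies by at most $2J(|S|+|\Omega|)$. \qed

\section{Quantum Metropolis move.}\label{SecMet}

We will use two standard consequences of the expansion in iterated commutators, which hold uniformly in $G$.
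Let $A$ be an operator on a bounded number of spins. First, by the Lieb-Robinson bound \cite{LR}, for $t$ in a bounded interval
$e^{itH_G}Ae^{-itH_G}$ is within $\epsilon_l\|A\|$ of an operator supported within distance $l$ of the support of $A$, where
$\epsilon_l\to0$ faster than any exponential. Second, for some $s_0>0$,
\begin{equation}\label{imag}
\|e^{sH_G}Ae^{-sH_G}\|\leq C_0\|A\|\quad\mbox{for }|s|\leq s_0.
\end{equation}
Both remain true if some terms of $H_G$ are omitted.

\begin{lemma}\label{Lmet}
There exists $c_0>0$ such that for each $\zeta>0$ there exists $r$ with the following property.
Given a graph $G$ and edges $e,e'$, there is a channel acting on a classical bit and on the spins in the $r$-views of
the endpoints of $e$ and $e'$, such that for every input state

(a) the bit is flipped with probability between $c_0$ and $1-c_0$;

(b) $\beta\,\tr\rho\,(H_{G+e}\oplus H_{G+e'})-\Ss(\rho)$ increases by at most $\zeta$.

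\noindent
The channel depends only on $e,e'$ and the union of these views, is compatible with isomorphisms, and is symmetric in $e,e'$.
\end{lemma}
{\bf Proof.} Let $H,H'$ be the sums of the terms $h_v$ of $H_{G+e},H_{G+e'}$ over the vertices $v$ within distance
$r-\varrho-1$ of the endpoints. For large $r$ we have
$H_{G+e}-H=H_{G+e'}-H'=:H''$. Take a smooth even compactly supported real function $f$ with $\|f\|_2=1$ and
$\|f'\|_2\leq\min(1,\zeta/2\beta)$. Define
$$
w(t)=e^{itH'}e^{-itH},\quad A_\omega=\int f(t)e^{-i\omega t}w(t)\,dt,\quad \gamma(\omega)=\min(1,e^{-\beta\omega}).
$$
We run for unit time the Lindblad evolution with jump operators $L_\omega=A_\omega\otimes|1\rangle\langle0|$ at rate
$\gamma(\omega)d\omega/2\pi$ and $L_\omega^*$ at rate $\gamma(-\omega)d\omega/2\pi$. It keeps the bit classical and is symmetric in $e,e'$.

Since $\|w'(t)\|\leq2J$, Plancherel's identity gives
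$$
\int A_\omega^*A_\omega\frac{d\omega}{2\pi}=1,\qquad \int\omega^2A_\omega^*A_\omega\frac{d\omega}{2\pi}\leq(1+2J)^2,
$$
and the same for $A_\omega A_\omega^*$. Hence, in any state, the bit flips at a rate between $\frac34e^{-2\beta(1+2J)}$ and $1$. This proves (a).

Integration by parts gives
$$
H_{G+e'}A_\omega-A_\omega H_{G+e}=\omega A_\omega+\int e^{-i\omega t}B(t)\,dt,\qquad B=if'w+f[H'',w].
$$
We have $w'(t)=ie^{itH'}(H'-H)e^{-itH'}w(t)$, and only exponentially many (in $r$) terms of $H''$ meet the support of $w$.
Therefore, the Lieb-Robinson bound shows that $\int\|B(t)\|^2dt\leq(\zeta/\beta)^2$ for large $r$. Let
$$
Q=\int\omega\,\bigl(\gamma(\omega)\,\tr\rho L_\omega^*L_\omega-\gamma(-\omega)\,\tr\rho L_\omega L_\omega^*\bigr)\frac{d\omega}{2\pi}.
$$
A jump operator $L$ changes the energy $\hat H=H_{G+e}\oplus H_{G+e'}$ at rate $\mathrm{Re}\,\tr\rho L^*[\hat H,L]$.
By the Cauchy-Schwarz inequality and Plancherel's identity, the derivative of the energy is at most $Q+\zeta/\beta$.
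By continuity we may assume that $\rho$ has positive eigenvalues $\rho_k$. In its eigenbasis,
$$
\frac{d\Ss}{dt}=\int\sum_{k,l}|\langle l|L_\omega|k\rangle|^2\bigl(\gamma(\omega)\rho_k-\gamma(-\omega)\rho_l\bigr)\log\frac{\rho_k}{\rho_l}\,\frac{d\omega}{2\pi}\geq\beta Q,
$$
because $\log(\rho_k/\rho_l)=\log\bigl(\gamma(\omega)\rho_k/\gamma(-\omega)\rho_l\bigr)+\beta\omega$. This proves (b). \qed

\section{Constrained interpolation.}\label{SecInt}

We now define one step of the interpolation. It starts from a state with $u\leq1-\alpha$ and increases $u$ by a small amount $\delta$.
All limits are taken as $n\to\infty$, and we pass to a subsequence whenever necessary. This happens finitely many times.

\medskip
{\bf Parameters.} They are rational, the same for all steps, and are chosen in the following order.
\begin{enumerate}
\item A small $\alpha>0$. Then $\Lambda\geq2\beta J+1$ and $C\geq 3$ with $\Lambda/(\log C-1)\leq\alpha^2$, the integer
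$T=\lceil1/(c_0\alpha^2)\rceil+1$, and the radius $r$ given by Lemma \ref{Lmet} for $\zeta=\alpha/T$.
\item A small $\eta>0$. It will determine a bound $k_*$ on the number of refinements below and a bound on the number of labels.
\item A large integer $T'$, and then a large integer $R$.
\item Scales $\theta_1\ll\delta_1\ll\theta_2\ll\delta_2\ll\cdots\ll\theta_{Rk_*+1}\ll1$, chosen from right to left.
\end{enumerate}
We set
$$
s_j=1-2\alpha+\frac{\alpha j}{R},\qquad \K=\frac1R\sum_{j=1}^R\K(s_j),\qquad \lambda_t=\alpha+(1-2\alpha)\frac{t-1}{T-1}
$$
for $0\leq j\leq R$ and $1\leq t\leq T$.

\medskip
{\bf Measurements.} Fix a measurement $(E_x)_{x\leq q^2}$ of one spin whose elements are positive definite and form a basis
of the $q\times q$ matrices. Measuring all spins at the beginning of the step would produce a configuration $\sigma$.
Let $\Sigma_v$ be the isomorphism class of the $r$-view of $v$ colored by $\sigma$. It takes values in a finite set ${\cal V}$.
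To {\it read} $\Sigma_v$ means to measure, and then reset, those spins in the view that have not yet been measured during this step.
We will read only a few views. Their law is the same as if all of $\sigma$ had been measured, so
we may treat $\sigma$ as defined everywhere.

\medskip
{\bf Labels.} We construct labelings $L^0,L^1,\ldots$ of $V$ in stages, starting from a constant $L^0$.
Stage $l$ uses independent uniform variables $U^l_f\in(0,1]$ attached to the slots $f$.

At stage $k\geq1$ we are given $L=L^{k-1}$. A slot is {\it free} if it has kind $0$ and $U_f^l>1-\alpha$ for all $l<k$.
The {\it type} of an edge consists of the labels of its endpoints and its mark. Let $\hat\rho$ be the empirical law of the types of the
free slots and let $\hat\pi$ be the law of the type under $\nu_0$. With $v$ a uniform vertex, define
\begin{equation}
{\cal E}(L)=\lim\e\,\KL(\hat\rho\|\hat\pi),\qquad {\cal I}(L)=\lim\Is(\Sigma_v;L_v).
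\end{equation}
If ${\cal E}(L)>\Lambda$ we stop, and call this {\it Case I}.

Otherwise, let $X_v=(L_v,\Sigma_v)$, with values in a finite set ${\cal X}$. Let $v_1,v_2,\ldots$ be new independent uniform vertices,
called {\it pins}, and let $Y_l=(v_l,X_{v_l})$. Let $D_j$ list the kinds of all slots and the edges of the slots with $U_f^k\leq s_j$. The numbers
$$h_{j,i}=\lim\Hs(X_v\,|\,v,D_j,Y_{\leq\lceil\theta_iN\rceil})\in[0,\log|{\cal X}|]$$
are nonincreasing in $j$ and $i$. Summing along diagonals, we find $i$ with $(k-1)R<i\leq kR$ such that
\begin{equation}\label{gap}
\frac1R\sum_{j=1}^R(h_{j-1,i}-h_{j,i+1})\leq\frac{2\log|{\cal X}|}{R}.
\end{equation}
We put $K=\lceil\theta_iN\rceil$, read the first $2K$ pins, and define
\begin{equation}\label{mu}
\mu_v^j=\frac1K\sum_{K\leq l<2K}\p(X_v=\cdot\,|\,D_{j-1},Y_{\leq l}).
\end{equation}
Let $\hat\mu^j_v$ be obtained by rounding each coordinate $x$ of $\mu_v^j$ to $\lfloor Qx+U\rfloor/Q$, where
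$Q=\lceil|{\cal X}|/\eta\rceil$ and the {\it offsets} $U$ are independent and uniform. Thus $\|\hat\mu_v^j-\mu_v^j\|_1\leq\eta$.
Consider the refined labeling $\tilde L^j=(L,\hat\mu^j)$, whose free slots must also satisfy $U_f^k>1-\alpha$. If
$$
{\cal E}(\tilde L^j)+{\cal I}(\tilde L^j)>{\cal E}(L)+{\cal I}(L)+\eta
$$
for some $j$, we set $L^k=\tilde L^j$ and go to the next stage. If not, we stop, and call this {\it Case II}.

Passing to an independent sample of the free slots, of fixed positive density, changes $\hat\rho$ by $O(N^{-1/2})$ and
$\e\,\KL(\hat\rho\|\hat\pi)$ by $O(N^{-1/2}\log N)$. We will do this without comment. In particular, refinement decreases
neither ${\cal E}$ nor ${\cal I}$. Since ${\cal I}\leq\log|{\cal V}|$, we stop at a stage
$k\leq k_*:=\lceil(\Lambda+\log|{\cal V}|)/\eta\rceil+2$. The number of labels is bounded independently of the choices in 3 and 4.
Note that $L$ is a function of the values of the pins, the auxiliary variables, the kinds, and the edges that are not free.

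\medskip
{\bf Moving the edges.} Let $L=L^{k-1}$ be the labeling at which we stopped, let $i$ be the last index chosen in (\ref{gap}), and let $\delta=\delta_i$.
(Since ${\cal E}(L^0)=0$, such an index exists.) Put each free slot into the {\it batch} $B$ independently with probability
$\delta'=\delta/((1-u)\alpha^{k-1})$. These slots change their kind to $1$, so $u$ becomes $u+\delta$.

Let $\nu_\lambda$ be the law of a {\it flagged} edge, which has flag $1$ and law $\nu_1$ with probability $\lambda$, and
flag $0$ and law $\nu_0$ otherwise. Every slot has its own independent {\it spare} edge from $\nu_1$ and, for each $t\leq T$, a list of $T'$ independent
{\it candidates} from $\nu_{\lambda_t}$. In Case I we replace each edge of the batch by its spare.

In Case II, a slot $f\in B$ starts from its old edge, with flag $0$, and makes $T$ {\it attempts}.
The {\it proposal} at attempt $t$ is the first candidate in the $t$-th list that has the same type as the old edge. This is the constraint.
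If there is no such candidate, the attempt is skipped. Otherwise we apply Lemma \ref{Lmet} to the current edge, the proposal and the rest
of the graph, and we accept the proposal if the bit flips.

To keep different slots apart, consider the balls of radius $r$ in $G$ around the endpoints of the old edge and of all the candidates of $f$, and let $N_f$ be their union.
We call $f$ {\it clean} if each ball around an endpoint of a candidate is disjoint from the other balls of $f$, and $N_f$ is disjoint from
$N_{f'}$ for all other $f'\in B$ and from the balls of radius $r$ around the pins read in this step.
Only clean slots make their attempts. Also, a slot of type $\tau$ is declared {\it kept} with probability
$\min(1,C\hat\pi(\tau)/\hat\rho(\tau))$, using another independent offset. A slot that is clean, is kept and ends with flag $1$ stores its
final edge. All other slots of the batch store their spares. This completes the step.

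The original edges, candidates and spares of all slots form a random graph that contains $G$ and is independent of the batch and the pins.
The sizes of its balls have bounded moments, and short cycles are rare because $n\to\infty$. Therefore, if $S$ is the set of slots of
the batch that are not clean and $\Omega=\bigcup_{f\in S}N_f$, then
\begin{equation}\label{clean}
\e(|S|+|\Omega|)\leq C'\delta^{3/2}N+o(N),\qquad \Hs(S,\Omega)\leq C'\delta^{3/2}\log(1/\delta)N+o(N),
\end{equation}
where $C'$ does not depend on the scales.

The construction is invariant under permutations of the slots and under permutations of the vertices that map blocks to blocks.
For (\ref{mu}) this follows by induction, since the law used to define it is invariant.

\section{Homogeneity of the blocks.}\label{SecHom}

Consider any fixed number of steps. We call the original edges $G_N$ and all the independent auxiliary variables
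{\it settings}. We take the uniform variables on the grid of multiples of $1/N!$, so that all settings range over finite sets.

The quantum operations form a circuit with a bounded number of layers. A layer has one gate for each vertex (when pins are read) or
one gate for each slot (performing all its attempts). The gates of a layer act on disjoint sets of spins of bounded size.
Each gate produces a {\it record} in a finite set. An idle gate, or a skipped attempt, records a uniform symbol. By Lemma \ref{Lmet}(a) and
the choice of $(E_x)$, every value of a record has probability bounded below, whatever the state. The {\it data} of a gate, meaning its
support and the operation that it performs, are functions of the settings and the earlier records.

The {\it history} $h$ is the list of all settings and records. It has $O(N)$ coordinates. Let $P$ be its law and let $d$ denote the
Hamming distance. We call a sequence of random histories {\it admissible} if their laws have relative entropy $o(N)$ with respect to $P$.
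A list $O(h)$ computed from the history is {\it stable} if
$$
\e\,d(h,h')=o(N)\ \Longrightarrow\ \e\,d(O(h),O(h'))=o(N)
$$
for every coupling of admissible $h$ and $h'$. We will use two simple facts. A random set of expected size $o(N)$ among $O(N)$ items has entropy $o(N)$.
An event of $P$-probability at most $e^{-aN}$, for a fixed $a>0$, has probability $o(1)$ under admissible laws.

\begin{lemma}\label{Lres}
Suppose that the data of all gates are stable. Let $h$ be admissible and let $S$ be a set of settings, coupled with $h$ in any way, with $\e|S|=o(N)$.
Let $\tilde h$ be obtained by resampling the settings in $S$ independently and leaving the records unchanged.
Then $\tilde h$ is admissible and $\D(h_S|S,h_{S^c})=o(N)$, where each setting has its own law as reference.
\end{lemma}
{\bf Proof.} We use induction on the number of layers. Let $\phi$ be the density of $P$ with respect to the product reference law in which the records are uniform.
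It is enough to prove that
\begin{equation}\label{dens}
\e\log\phi(h)-\e\log\phi(\tilde h)\leq o(N).
\end{equation}
Indeed, $\D(h|S)\leq\e\log\phi(h)+o(N)$ by admissibility, and
$$\e\log\phi(\tilde h)\leq\D(\tilde h)\leq\D(\tilde h|S)=\D(h|S)-\D(h_S|S,h_{S^c}).$$
Thus (\ref{dens}) forces all these inequalities to be equalities up to $o(N)$, which gives both claims.
When there are no layers, $\phi=1$.

Let $y$ be the records, let $G,\tilde G$ be the original graphs in $h,\tilde h$, and let $g,\tilde g$ be the gate data computed from $h,\tilde h$.
By the induction hypothesis, $\tilde h$ without its last layer is admissible, so $\e\,d(g,\tilde g)=o(N)$. If $E(g,y)$ is the measurement operator
of the outcome $y$ in the circuit with data $g$, then
$$
\frac{\phi(h)}{\phi(\tilde h)}=\frac{\tr\rho_GE(g,y)}{\tr\rho_{\tilde G}E(g,y)}\cdot\frac{\tr\rho_{\tilde G}E(g,y)}{\tr\rho_{\tilde G}E(\tilde g,y)}.
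$$
The forward light cones of the gates where $g$ and $\tilde g$ differ contain $O(d(g,\tilde g))$ gates. The records outside these cones have the same law in both circuits, and
each record inside has conditional probability bounded below. Hence the logarithm of the second factor is $O(d(g,\tilde g))$.

For the first factor, take a small $a>0$ and $\kappa=a/(2+2a)$. By (\ref{imag}) and Duhamel's formula,
$\|\rho_{\tilde G}^{-\kappa}\rho_G^{\kappa}\|\leq e^{C_0|S|}$. Since $(1-2\kappa)(1+a)=1$, H\"older's inequality gives
$$\tr\bigl(\rho_{\tilde G}^{-\kappa}\rho_G\rho_{\tilde G}^{-\kappa}\bigr)^{1+a}\leq e^{C_0|S|}.$$
The monotonicity of the sandwiched R\'enyi divergence \cite{FrL} states that the left side is at least $\sum_y P_1(y)^{1+a}P_2(y)^{-a}$,
where $P_1,P_2$ are the outcome laws of any one measurement on $\rho_G,\rho_{\tilde G}$. We apply this to the adaptive circuit with the settings of $h$.
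It shows that, if $h$ had law $P$ and $S$ were independent of $h$, then the $a$-th power of the first factor times $e^{-C_0|S|}$ would have mean at most one.
The actual law of $(h,S)$ has relative entropy $o(N)$ with respect to that law. The entropy inequality now bounds the expected logarithm of
the first factor by $o(N)$. \qed

\begin{lemma}\label{Lstab}
All labelings, graphs and gate data in the construction are stable.
\end{lemma}
{\bf Proof.} We use induction in the order of construction. Given $\epsilon>0$, a union bound gives $\gamma>0$ such that, outside an event of
exponentially small $P$-probability, every set of $\gamma N$ vertices meets at most $\epsilon N$ original edges, candidates, spares and pins.
Iterating this, we see that under admissible laws a change of $o(N)$ inputs affects $o(N)$ views, proposals and sets $N_f$.
Similarly, outside such an event, at most $\epsilon N$ offsets are within $\gamma$ of the thresholds with which they are compared.
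The expected number of slots kept is Lipschitz in $(\hat\rho,\hat\pi)$ for each type. Hence every operation except (\ref{mu}) preserves stability, and it remains to show that
\begin{equation}\label{mustab}
\e\sum_v\|\mu_v^j(h)-\mu_v^j(h')\|_1=o(N).
\end{equation}

Let $O$ be the list of the entries of $D_{j-1}$, followed by the pins $Y_1,\ldots,Y_{2K}$. Each entry $O_l$ is a function of a bounded group of settings $z_l$
(the edges attached to a slot, or the position of a pin) and of a symbol $x_l$ from a finite set. The groups are disjoint and the list $x$ of symbols is stable by induction.
As reference for $O_l$ we take its law when $z_l$ has its own law and $x_l$ is uniform.

Let $S$ be the set of entries where $O(h)\neq O(h')$, so that $\e|S|=o(N)$. Resample $z_S$ in $h$ to obtain $\tilde h$.
By Lemma \ref{Lres}, $\tilde h$ is admissible. Therefore $x(h)$ and $x(\tilde h)$ differ in $o(N)$ places, and $\Hs(x(h)|\tilde h)=o(N)$.
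Since $O_{S^c}$ is determined by $S,\tilde h$ and $x(h)$, (\ref{chain}) and Lemma \ref{Lres} give
\begin{equation}\label{small}
\D(O_S|S,O_{S^c})\leq\D(z_S|S,\tilde h)+\Hs(x(h)|\tilde h)+O(\e|S|)=o(N).
\end{equation}

For an entry $l\notin S$ consider three laws of $O_l$: its conditional law under $P$ given $O_{<l}$; its actual conditional law given $S$ and $O_{<l}$;
and its actual conditional law given $S$ and the entries before $l$ that are outside $S$. By the chain rule, the expected relative entropies of the second law
with respect to the first sum to $o(N)$, because $h$ is admissible and $\Hs(S)=o(N)$. Those of the second law with respect to the third sum to at most
$\D(O|S)-\D(O_{S^c}|S)$, which is (\ref{small}). The same holds for $h'$, and the third law is common to $h$ and $h'$.

By Pinsker's inequality, the total variation distances between the first laws for $h$ and $h'$ sum to $o(N)$. For the pin $Y_{l+1}$, the first law is
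$$(v,x)\mapsto N^{-1}\p(X_v=x\,|\,D_{j-1},Y_{\leq l}).$$
Averaging over $K\leq l<2K$ proves (\ref{mustab}). \qed

We can now prove the main result of this section. The outcomes of quantum measurements are not functions of independent variables,
so the usual concentration inequalities do not apply to them.

\begin{lemma}\label{Lhom}
Let $L$ be any of the labelings above, including the $\tilde L^j$. If $\hat p_i$ is its empirical law in the $i$-th block and $\hat p$ is its empirical law in $V$, then
$$\e\,\frac1b\sum_{i\leq b}\|\hat p_i-\hat p\|_1\to0.$$
\end{lemma}
{\bf Proof.} We first put stability in a pointwise form. If $O$ is stable and $\epsilon>0$, there exist $\gamma>0$ and, for large $N$, a set ${\cal G}$ with
$P({\cal G})\geq1-\epsilon$ such that
\begin{equation}\label{point}
h,h'\in{\cal G},\ d(h,h')\leq\gamma N\ \Longrightarrow\ d(O(h),O(h'))\leq\epsilon N.
\end{equation}
To see this, take a maximal symmetric measure with marginals at most $P$ on the pairs that violate the implication. The histories at which the marginal
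equals $P$ meet all such pairs, so we may take ${\cal G}$ to be their complement if the total mass is at most $\epsilon$. Otherwise the normalized measure is a coupling
whose marginals are at most $P/\epsilon$. By stability this cannot occur along a sequence with $\gamma\to0$.
We will apply (\ref{point}) to $L$ and to the gate data of each layer, viewed as functions of the earlier history, and write ${\cal G}$ for the intersection of the resulting sets.

Fix a label $x$, a number $\epsilon>0$ and signs $\xi_i$, and let
$$
f=\frac1b\sum_{i\leq b/2}\xi_i\bigl(\hat p_{2i-1}(x)-\hat p_{2i}(x)\bigr).
$$
We may assume that ${\cal G}$ is invariant under the swap of blocks $2i-1$ and $2i$ for all $i$, which changes the sign of $f$.

The initial state is invariant in law under permutations of $V$. We can therefore generate it by drawing a graph $G_0$ with its Gibbs state and applying
a uniform permutation $\Pi$. We fix $G_0$, and assume, as holds with probability tending to one, that small sets of vertices meet few of its edges.
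We write $\Pi$ as a product of $N$ independent transpositions in the usual way. Changing one of them changes $\Pi$ in at most three places.

Now make the whole process unitary. Store each of these transpositions, and each setting other than the original edges, in a register whose
initial vector has the square roots of the probabilities as amplitudes. Give each gate an ancilla containing its record, and fix a unitary dilation for each value of the gate data.
The process becomes a unitary $U$ that first permutes the spins and then applies the layers, each controlled by the settings and the earlier records.
There are $m_0=O(N)$ registers and ancillas. Let $P_0$ be the projection onto their initial product vector, and let $\hat N$ count those that are not in their initial vector.
Let $P_\pm=U^*\,{\bf 1}(h\in{\cal G},\ \pm f>\epsilon)\,U$. For every input state of the spins the law of the history is invariant under the swap, because $\Pi$ is uniform. Hence
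\begin{equation}\label{sym}
P_0P_+P_0=P_0P_-P_0.
\end{equation}

We claim that, for suitable ${\cal G}$ and $\gamma>0$, we have $P_+AP_-=0$ whenever $A$ acts on at most $\gamma N$ registers and ancillas.
Fix two values of the settings and records that give histories in ${\cal G}$. Let $A_t$ be the matrix element, between these values of the settings and of the first $t$ layers of records,
of the operator $A$ conjugated by the permutation and the first $t$ layers. We show by induction that either $A_t=0$, or the two histories up to layer $t$ are within distance $\gamma_tN$ and
$A_t$ acts on at most $\gamma_tN$ spins and ancillas. For $t=0$ this follows from the properties of $\Pi$ and $G_0$. To pass to $t+1$, note that by (\ref{point}) the two
versions of layer $t+1$ differ in a small fraction of the gates. All common gates that avoid the support of $A_t$ cancel, so the conjugated operator acts on a small fraction of the spins and ancillas.
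Its matrix element vanishes unless the new records agree outside this support. Choosing the constants backwards from the last layer, we can make the final $\gamma_t$
so small that the two values of $f$ differ by at most $\epsilon$, while $P({\cal G})$ is as close to one as we wish. This proves the claim.

Let $k=\lfloor\gamma N/2\rfloor$, $l=\lfloor\kappa m_0\rfloor$, and let $T_k$ be the Chebyshev polynomial. The polynomial
$$
g(z)=\prod_{i\leq l}\Bigl(1-\frac zi\Bigr)\,T_k\Bigl(\frac{m_0+l-2z}{m_0-l}\Bigr)\Big/T_k\Bigl(\frac{m_0+l}{m_0-l}\Bigr)
$$
satisfies $g(0)=1$ and $|g(z)|\leq2(em_0/l)^le^{-2k\sqrt{l/m_0}}$ for $z=1,\ldots,m_0$. For small $\kappa>0$ its degree is at most $\gamma N$ and the bound is
at most $e^{-2aN}$ for some $a>0$. Thus $\|P_0-g(\hat N)\|\leq e^{-2aN}$, while $P_+g(\hat N)P_-=0$ by the claim. Using (\ref{sym}),
$$
\|P_0P_+P_0\|^2=\|P_0P_+P_0P_-P_0\|\leq\|P_+P_0P_-\|\leq e^{-2aN}.
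$$
Therefore $\p(h\in{\cal G},f>\epsilon\,|\,G_0)\leq e^{-aN}$. Since $b=o(N)$, we can take a union bound over the $2^{b/2}$ choices of signs.
It gives $\e|\hat p_1(x)-\hat p_2(x)|\to0$, and the lemma follows by the symmetry between blocks. \qed

\section{Reduction of the main results to an a priori estimate.}\label{SecRed}

We write $o_\alpha$ for a quantity that depends only on $\alpha$ and the model and tends to zero with $\alpha$.
The following estimate is proved in Appendix \ref{AppA}.

\begin{proposition}\label{Prop}
Given $\alpha$, the other parameters can be chosen so that, for large $n$ along the subsequence, each step increases both $\Phi$ and $\K$ by at most $o_\alpha\,\delta N$.
\end{proposition}

\noindent
{\bf Proof of Theorem \ref{Th1}.} Start from a subsequence that attains the upper limit, and perform steps until $u>1-\alpha$.
Their number is at most $1/\delta_1$ and the sum of their sizes is at most one. At the end,
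$$\Phi\leq-NF_N+o_\alpha N,\qquad\K(s_1)\leq\K\leq o_\alpha N.$$
Let $G^*$ consist of the edges of kind $1$ that are revealed at level $s_1$. It omits at most $3\alpha m$ edges on average, so (\ref{Gibbs}) gives
$\e\log Z(G^*)\geq NF_N-o_\alpha N$.

Changing one edge changes $\log Z$ by at most $2\beta J$. By the bounded differences inequality and the entropy inequality, $\e\log Z(G^*)$ exceeds
its value under the reference law by at most $2\beta J\sqrt{m\K(s_1)}$. Under the reference law, $\log Z$ is a sum over the blocks, and each block
contains a binomial number of independent uniform edges, with mean $(c+O(\alpha))n+O(1)$. Hence
$$\e\log Z(G^*)\leq NF_n+o_\alpha N+o(N).$$
Letting $\alpha\to0$ finishes the proof. \qed

\noindent
{\bf Proof of Theorem \ref{Th2}.} The graphs $G_N$ and $G_{N'}$ can be coupled to differ in $O(|N-N'|+1)$ edges on average, so
$F_N-F_{N'}\to0$ when $N'/N\to1$. Choose $n\to\infty$ along which $F_n$ tends to its lower limit, and $N$ with $N/n\to\infty$ along which $F_N$ tends to its upper limit.
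Rounding $N$ to an even multiple of $n$ and applying Theorem \ref{Th1} shows that the two limits agree. \qed

\appendix

\section{Proof of the a priori estimate.}\label{AppA}

We use the notation of the stage $k$ at which the refinement stopped. We call a quantity {\it negligible} if its upper limit can be made arbitrarily small by the
choices in items 3 and 4 of Section \ref{SecInt}. A negligible quantity may be multiplied by a constant that depends on the number of labels.
We write $\eps$ for an error that is the sum of a negligible quantity and one that tends to zero with $\eta$, uniformly in the number of labels.
Such errors can be made arbitrarily small once the parameters in item 1 are fixed. All estimates are uniform in the state at the beginning of the step.

Let us retain in $\Phi$ the uniform variables, the batch, and the positions and values of the pins that are read.
The independent variables cost nothing. Reading and storing the pins affects $O(\theta_iN)$ spins and symbols, so it increases $\Phi$ by a negligible multiple of $\delta N$.
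After this, $L$ is a function of the retained data other than the edges in the batch.

In Case I the proposition is now immediate. By (\ref{types}), the conditional relative entropy of the edges in the batch is at least $(\Lambda-o(1))\delta m$.
Replacing them by spares removes this term, does not decrease the entropy of the spins, and increases $\beta$ times the energy by at most $2\beta J\delta m$ on average.
It also cannot increase any $\K(s)$. In the rest of this appendix we consider Case II.

\subsection{Conditional independence.}

For $1\leq j\leq R$ we write $\mu_v=\mu_v^j$ and $\hat\mu_v=\hat\mu^j_v$. All bounds that involve $j$ are understood on average over $j$.

\begin{lemma}\label{Lfac}
Let $W$ be conditionally independent of $(X,Y_{\leq2K})$ given $D_j$, and let $\Hs(Z|W)\leq C'\delta N$, where $C'$ does not depend on the scales. Suppose that
$$\sigma(D_{j-1},Y_{\leq2K})\subseteq\F\subseteq\sigma(D_j,Y_{\leq2K},W,Z).$$
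Let $a_1,\ldots,a_l$ be the endpoints of a fixed number of edges drawn from $\nu_0$ or $\nu_1$ independently of everything else.
Then the expected total variation distance between the conditional law of $(X_{a_1},\ldots,X_{a_l})$ given $(\F,a_1,\ldots,a_l)$ and
$\mu_{a_1}\otimes\cdots\otimes\mu_{a_l}$ is negligible.
\end{lemma}
{\bf Proof.} Let $v$ be a uniform vertex. The pins after the first $2K$ are independent of $X,D_j,W,Z$, so the chain rule gives
$$
\sum_{2K\leq t<\theta_{i+1}N}\Is(X_v;Z\,|\,v,D_j,Y_{\leq t},W)\leq\Hs(Z|W).
$$
Some term is therefore $O(\delta/\theta_{i+1})$, which implies
$$\Hs(X_v|v,\F)\geq h_{j,i+1}-O(\delta/\theta_{i+1})-o(1).$$
By (\ref{gap}) and Pinsker's inequality, the conditional law of $X_v$ given $\F$ is at negligible distance from its conditional law given $(D_{j-1},Y_{\leq K})$.
The same holds for each term of (\ref{mu}). This proves the lemma for one vertex.

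For several vertices we use induction, adding the previous vertices to $W$ and their values of $X$ to $Z$.
For an edge from $\nu_1$, we first draw $p$ vertices in every block and only afterwards choose the block. The previous endpoints in all blocks
add $O(b)=o(N)$ to the entropy of $Z$, and the next endpoint is a uniform vertex independent of them. \qed

Let $\omega_x$ be the conditional law of $\Sigma_v$ given $L_v=x$ for a uniform $v$, and let $\mu_v(x)=\sum_\Sigma\mu_v(x,\Sigma)$.
In Case II we have $\lim\Is(\Sigma_v;\hat\mu_v|L_v)\leq\eta$. By Lemma \ref{Lfac}, the conditional law of $X_v$ given $\hat\mu_v$ is within $\eps$ of $\mu_v$ on average.
Pinsker's inequality then gives
\begin{equation}\label{local}
\e\sum_{x,\Sigma}|\mu_v(x,\Sigma)-\mu_v(x)\omega_x(\Sigma)|\leq\eps.
\end{equation}
In words, once the label of a vertex is known, the data say nothing more about the spins around it.

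Lemma \ref{Lfac} for two vertices, through a computation of the second moment, also shows that
\begin{equation}\label{emp}
\frac1N\sum_v{\bf 1}(L_v=x,\hat\mu_v=z)-\frac1N\sum_v\mu_v(x){\bf 1}(\hat\mu_v=z)
\end{equation}
is negligible in $L^1$ for all $x$ and $z$.

\subsection{The motion of one edge.}

The variables $U^k$ are not used to move the edges. For a fixed $j$, we may therefore couple them with the batch by letting $B$ consist of the free slots with
$$U_f^k\in(s_j(1-\delta'),s_j]\cup(1-\delta'(1-s_j),1].$$
Indeed, the events $f\in B$ and $U_f^k\leq s_j$ remain independent. Since $\delta'<\alpha/R$, no edge of the batch appears in $D_{j-1}$.
Let $B_j$ be the set of slots in $B$ with $U_f^k\leq s_j$, and let $D^-$ be $D_j$ with their edges removed.

We will study a {\it sequential} version of the step. In it the slots of $B_j$ are treated in increasing order, and in deciding whether a slot is clean we ignore the
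candidates of all other slots except the earlier slots of $B_j$. The candidates of a slot are then independent of the results of the earlier slots.
On the slots that are clean in the original sense the two versions have the same joint law, since these slots act on disjoint spins.

For $f\in B_j$, let $\F_f$ be generated by $U^k$, $B$, $D^-$, $Y_{\leq2K}$, the offsets used for $\hat\mu$, the laws $\hat\rho$ and $\hat\pi$,
the empirical law of the types in $B_j$, and the types and new edges of the earlier slots.
Let $w_f$ be the conditional density with respect to $\nu_1$, given $\F_f$, of the new edge of $f$ on the event that the spare is not used.
For a type $\tau=(x_1,\ldots,x_p,\mbox{mark})$ and an edge $e$ with endpoints $a_1,\ldots,a_p$, define
$$
\mu_e(\tau)={\bf 1}(\mbox{the marks agree})\prod_{l\leq p}\mu_{a_l}(x_l),\qquad
\bar w(e)=\sum_\tau\min\Bigl(\frac{\hat\rho(\tau)}{\hat\pi(\tau)},C\Bigr)\mu_e(\tau).
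$$
Let $\psi(x)=x\log x-x+1$. Since $\psi(x)\geq x(\log x-1)$ and ${\cal E}(L)\leq\Lambda$,
\begin{equation}\label{trunc}
\e\sum_\tau(\hat\rho(\tau)-C\hat\pi(\tau))_+\leq\alpha^2+o(1).
\end{equation}

\begin{lemma}\label{Lone}
On average over $f\in B_j$, the probability $P_t$ that $f$ has flag $1$ after attempt $t$ satisfies
\begin{equation}\label{lag}
P_t\geq\lambda_t-(1-c_0)^t-\frac1{c_0(T-1)}-\alpha^2-\eps,
\end{equation}
the spare is used with probability at most $3\alpha+\eps$, and
\begin{equation}\label{close}
\e\int(w_f-\bar w)_+d\nu_1\leq\eps,\qquad\e\int|w_f-\bar w|d\nu_1\leq3\alpha+\eps.
\end{equation}
Moreover, $w_f\leq TT'$, and $w_f\leq CT/\alpha+o(1)$ in probability.
\end{lemma}
{\bf Proof.} By the symmetry between slots, the type of $f$ given $\F_f$ is a uniform sample from the types of the remaining slots of $B_j$.
Hence, apart from the last $o(N)$ slots, the conditional probability that $f$ has type $\tau$ and is kept is
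$\min(\hat\rho(\tau),C\hat\pi(\tau))+o(1)$.
Given the labels and the type $\tau$, the part of a proposal with flag $1$ has density at most $\min(T',1/(\alpha\hat\pi(\tau)))$ with respect to $\nu_1$,
supported on the edges of type $\tau$. The new edge is one of the $T$ proposals, and this gives the last assertion.

The kept types with $\hat\pi(\tau)<\kappa$ have probability at most $C\kappa$ times the number of types. For the other types an attempt is skipped with probability at
most $(1-\alpha\kappa)^{T'}$. Taking $\kappa$ small and then $T'$ large makes both probabilities negligible. By (\ref{clean}), so is the probability that $f$ is not clean.

Next we introduce $\sigma$. Run the earlier slots and measure all spins that they did not touch. Complete the result to a configuration $\sigma$ by sampling from the
conditional law of the missing coordinates, given the measured ones and the classical data available before any edge was moved. Then $\sigma$ has its original
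joint law with these data and is independent of all the candidates of the batch. Let $\Sigma^{old}$ describe the old edge of $f$ together with the
union of the $r$-views of its endpoints in the graph without this edge, colored by $\sigma$, up to isomorphism.

If $f$ is clean, its sequence of acceptances is the outcome of a measurement of the spins in the views of its old edge and of its proposals.
Expand the operators of this measurement in the basis of tensor products of the $E_x$. We obtain a function $g$ of the outcome, of $\Sigma^{old}$ and
of the views $\Sigma_a$ at the endpoints of the proposals, with the following property. The probability of an outcome, jointly with any event
determined by the data obtained before $f$ is run, is the expectation of $g$ on this event. The function $g$ may be negative, but it is bounded in terms of the model, $r$ and $T$.

Let $\F_f^+$ be generated by $\F_f$, the type $\tau$ of $f$, the decision to keep $f$, and $\Sigma^{old}$. Lemma \ref{Lfac} applies to $\F_f^+$. Indeed, we can let $W$ contain $U^k$, the offsets, and
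the candidates and spares of the earlier slots. Given $W$ and $D_j$, the remaining information consists of $O(\delta N)$ symbols from finite sets and a few empirical laws.
By Lemma \ref{Lhom}, the probability of type $\tau$ under $\nu_{\lambda_t}$ is $\hat\pi(\tau)+o(1)$. It follows that, given $\F_f^+$ and up to a negligible error,
the proposals are independent, and the $t$-th proposal together with the views at its endpoints has law
$$
\frac{\nu_{\lambda_t}(e)}{\hat\pi(\tau)}\,{\bf 1}(\mbox{the marks agree})\prod_{l\leq p}\mu_{a_l}(x_l,\Sigma_{a_l}).
$$
Since a kept slot has type $\tau$ with probability at most $C\hat\pi(\tau)+o(1)$, we can use (\ref{local}) to replace this law by
\begin{equation}\label{prod}
\frac{\nu_{\lambda_t}(e)\mu_e(\tau)}{\hat\pi(\tau)}\prod_{l\leq p}\omega_{x_l}(\Sigma_{a_l}).
\end{equation}
The total error is at most $pTC$ times that in (\ref{local}), plus a negligible term. In particular, the factor does not depend on the number of labels.
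By Lemmas \ref{Lhom} and \ref{Lfac}, both $\int\mu_e(\tau)d\nu_0$ and $\int\mu_e(\tau)d\nu_1$ equal $\hat\pi(\tau)$ up to a negligible error.

In (\ref{prod}) the views are independent of the flag and of the position of the edge. We now integrate $g$ and average over $\Sigma^{old}$.
For a kept slot, given $\F_f$ and $\tau$, we obtain the following description, up to an error $\eps$ in total variation.
The acceptances are independent of the proposals; the flags are independent and equal to $1$ with probabilities $\lambda_t$; and a proposal with flag $1$
has density $\mu_e(\tau)/\hat\pi(\tau)$ with respect to $\nu_1$.

Each attempt is accepted with conditional probability at least $c_0$. Thus there is no acceptance up to time $t$ with probability at most $(1-c_0)^t$, and the
expected time since the last acceptance is at most $1/c_0$. Together with (\ref{trunc}), this gives (\ref{lag}), even on the event that $f$ is kept.
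Taking $t=T$ bounds the probability of using the spare. Finally, up to an error $\eps$, the function $w_f$ is the sum that defines $\bar w$ with each term
multiplied by a number in $[0,1]$. Comparing the total masses gives (\ref{close}). \qed

\subsection{Control of $\Phi$.}

Consider the {\it ideal} step in which all slots of the batch, clean or not, make their attempts one after another, always using the current graph in Lemma \ref{Lmet}.
During attempt $t$ we use $\nu_{\lambda_t}$ as the reference law of the slot.

Given the other retained data, which determine the labels, the proposal kernel is reversible with respect to $\nu_{\lambda_t}$. Retain the proposal, with this kernel as
its reference law. This does not change $\Phi$. Given the unordered pair formed by the current edge and the proposal, the bit that tells which of them is current is uniform
under the reference law. By Lemma \ref{Lmet}(b), the move increases $\Phi$ by at most $\zeta$. We then forget the unused edge. The $T$ attempts cost at most $T\zeta=\alpha$ per slot.

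It remains to pay for the changes of the reference law. The first one, from $\nu_0$ to $\nu_{\lambda_1}$, costs $-\log(1-\alpha)$ per slot.
Let $\ell_t=\log(\lambda_t/(1-\lambda_t))$. The change from $\lambda_t$ to $\lambda_{t+1}$ costs
$$
\KL\bigl(\mathrm{Ber}(\lambda_t)\|\mathrm{Ber}(\lambda_{t+1})\bigr)+(\lambda_t-P_t)(\ell_{t+1}-\ell_t).
$$
Here we may use (\ref{lag}), because the ideal and sequential versions agree on the clean slots. The first term is at most $2/(\alpha(T-1)^2)$. Also,
$\ell_{t+1}-\ell_t\leq2/(\alpha(T-1))$ and $\ell_T-\ell_1\leq2\log(1/\alpha)$. By the choice of $T$, the sum over $t$ is at most
$6\alpha+2(\alpha^2+\eps)\log(1/\alpha)$.

Finally, we compare the actual step with the ideal one. In the ideal step, the slots that are not clean act only on the spins in the set $\Omega$ of (\ref{clean}).
Apply Lemma \ref{Lchange} with this $\Omega$ and with $S$ equal to the set of all slots that use their spares. The other slots of the batch have flag $1$, so
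replacing their reference law $\nu_{\lambda_T}$ by $\nu_1$ only lowers $\Phi$. The set $S$ is on average a fraction at most $3\alpha+\eps$ of the batch,
which is retained. By (\ref{clean}), the comparison costs at most $(o_\alpha+\eps)\delta N$. Forgetting the retained variables proves the estimate for $\Phi$.

\subsection{Control of $\K$.}

Let $E$ and $E'$ be the lists of old and new edges in $B_j$. Given the old kinds, the old graph is independent of the uniform variables of this step, and the edges in $D^-$ do not move.
By (\ref{chain}), the increase of $\K(s_j)$ is at most
\begin{equation}\label{diff}
\D(E'|D^-,U^k,B)-\D(E|D^-,U^k,B),
\end{equation}
where the reference laws are $\nu_1$ for $E'$ and $\nu_0$ for $E$.

Let $\hat\rho^\mu$ be the empirical law in $E$ of the types defined by the labeling $\hat\mu$ alone, and let $\hat\pi^\mu$ be their law under $\nu_0$.
This labeling is a function of $D_{j-1}$, the offsets and the pins, and the values of the pins have entropy at most $2K\log|{\cal X}|$. By (\ref{chain}) and (\ref{types}),
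\begin{equation}\label{old}
\D(E|D^-,U^k,B)\geq s_j\delta m\bigl(\e\,\KL(\hat\rho^\mu\|\hat\pi^\mu)-\eps\bigr).
\end{equation}

For the first term of (\ref{diff}), we condition on the set of slots that are not clean. By (\ref{chain}) and (\ref{clean}), this allows us to pass to the sequential version
at a negligible cost per slot. If a slot uses its spare with probability $\iota$, then by convexity its relative entropy given $\F_f$ is at most
$$\int w_f\log\frac{w_f}{1-\iota}\,d\nu_1\leq\int\psi(w_f)\,d\nu_1.$$
The chain rule therefore gives
\begin{equation}\label{new}
\D(E'|D^-,U^k,B)\leq\e\sum_{f\in B_j}\int\psi(w_f)\,d\nu_1+\eps\delta N.
\end{equation}

Let $\chi$ be a concave modulus of continuity of $\psi$ on $[0,1]$. Since $\psi'=\log$, for functions $0\leq w\leq C_1$ and $w'\geq0$ on a probability space, with $C_1\geq1$, we have
\begin{equation}\label{psi}
\int\psi(w)\leq\int\psi(w')+\log C_1\int(w-w')_++\chi\Bigl(\int|w-w'|\Bigr).
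\end{equation}
By Lemma \ref{Lone} and (\ref{psi}) with $C_1=2CT/\alpha$, we can replace $w_f$ by $\bar w$ in (\ref{new}) at a cost of $o_\alpha+\eps$ per slot.

We have arrived at the term without a sign,
$$\int\psi(\bar w)\,d\nu_1-\int\psi(\bar w)\,d\nu_0.$$
The function $\bar w$ is bounded by $C$. Up to an error $\eps$, its value on an edge depends only on the mark and the labels $\hat\mu$ at the endpoints.
By Lemma \ref{Lhom} these have asymptotically the same law under $\nu_1$ and $\nu_0$, so the term is at most $\eps$ in $L^1$.

It remains to compare $\bar w$ with $w^*=\hat\rho^\mu/\hat\pi^\mu$. Let $\tilde\rho$ and $\tilde\pi$ be the analogues of $\hat\rho$ and $\hat\pi$ for $\tilde L^j$.
The chain rule and the definition of Case II give
$$
\lim\e\,\KL\Bigl(\tilde\rho\,\Big\|\,\frac{\hat\rho}{\hat\pi}\,\tilde\pi\Bigr)={\cal E}(\tilde L^j)-{\cal E}(L)\leq\eta,
$$
with $\hat\rho$ computed here on the same slots as $\tilde\rho$. So $\tilde\rho$ is within $\eps$ of $(\hat\rho/\hat\pi)\tilde\pi$.
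The latter measure dominates $\min(\hat\rho/\hat\pi,C)\tilde\pi$, and by (\ref{trunc}) their masses differ by at most $\alpha^2+o(1)$ on average.
Now take the marginals on the types defined by $\hat\mu$. By (\ref{emp}), the marginal of $\min(\hat\rho/\hat\pi,C)\tilde\pi$ has density within $\eps$ of $\bar w$. Hence
$$
\e\int(\bar w-w^*)_+d\nu_0\leq\eps,\qquad\e\int|\bar w-w^*|d\nu_0\leq\alpha^2+\eps.
$$
Using (\ref{psi}) once more,
$$\e\int\psi(\bar w)\,d\nu_0\leq\e\,\KL(\hat\rho^\mu\|\hat\pi^\mu)+o_\alpha+\eps.$$
The main terms of (\ref{old}) and (\ref{new}) cancel, and the average of (\ref{diff}) over $j$ is at most $(o_\alpha+\eps)\delta N$.
Making $\eps\leq\alpha$ finishes the proof of Proposition \ref{Prop}. \qed

\section{Models reducible to local rules.}\label{AppB}

{\bf Proof of Theorem \ref{Th3}.} We have $|\log\tr e^{-\beta H}-\log\tr e^{-\beta H'}|\leq\beta\|H-H'\|$.
We can therefore approximate $h_e$ in $L^1$ and assume that it takes finitely many values with rational probabilities, so that it is a function of a uniform mark.
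Then $N^{-1}\log\tr e^{-\beta H}$ concentrates exponentially, by the bounded differences inequality, both for $G_N$ and for the configuration model.
The configuration model is simple with probability bounded below and is uniform on this event. So it is enough to prove the convergence of the expectations in these two models.

For $G_N$, keeping only the edges of $G_N^\circ$ gives a local rule. The expected fraction of deleted edges tends to zero as $\Delta\to\infty$, uniformly in $N$,
and Theorem \ref{Th2} applies.

For the configuration model, give each vertex $d$ half-edges. Consider $G_N$ with $p=2$ and with $c$ equal to an integer $I$. Let the mark of an edge also specify
a half-edge at each endpoint and a round in $\{1,\ldots,I\}$. In each round, accept an edge of this round if its two half-edges are distinct, are still unmatched,
and belong to no other edge of this round. The accepted edges form a partial matching whose law is invariant under all permutations of the half-edges.
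Completing it uniformly produces the configuration model. The limiting fraction of unmatched half-edges satisfies
$$x_0=1,\qquad x_{t+1}=x_t-\frac2d\,e^{-4/d}x_t^2,$$
so it tends to zero as $I\to\infty$. Whether an edge is accepted depends only on its neighborhood of radius $I$. Applying the same procedure to $G_N^\circ$, and
placing $h_e$ on the accepted edges, gives a local rule. As $\Delta\to\infty$ this changes a vanishing fraction of the accepted edges.
The free energy of the configuration model is thus a uniform limit, up to $o(1)$, of free energies covered by Theorem \ref{Th2}.

Finally,
$$0\leq\frac1{\beta N}\log\tr e^{-\beta H}+\frac{\lambda_{\min}(H)}N\leq\frac{\log q}\beta,$$
and letting $\beta\to\infty$ proves the convergence of the ground state energy. \qed

\end{document}
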